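\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question*}{Question}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\E{\mathbb E}
\def\cO{\mathcal O}\def\cP{\mathcal P}\def\cC{\mathcal C}\def\cN{\mathcal N}
\def\cK{\mathcal K}\def\cD{\mathcal D}\def\cV{\mathcal V}\def\cR{\mathcal R}
\def\cJ{\mathcal J}\def\cI{\mathcal I}
\def\bfm{\mathbf m}\def\bfq{\mathbf q}\def\bft{\mathbf t}
\def\tv{\tilde v}\def\ttil{\tilde t}
\def\eps{\varepsilon}\def\le{\leqslant}\def\ge{\geqslant}

\begin{document}
\title{Many very smooth values of quadratic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract} Let $f\in\Z[t]$ be quadratic. We give a lower bound for the number of $n\le x$ such that $f(n)$ has no prime factor exceeding $x^{1/u}$, uniformly for $u\le(\log x)^{1/30}$. For fixed $u$ the bound is within a power of $\log x$ of the truth. At the other end of the range, it supplies $x^{1-o(1)}$ integers $n\le x$ for which every prime factor of $f(n)$ is at most $\exp((\log x)^{29/30})$.\end{abstract}
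\maketitle

\section{Introduction} This paper concerns the frequency of smooth values of polynomials. A non-zero integer is $y$-{\it smooth} if it has no prime factor exceeding $y$. For $f\in\Z[t]$, we denote by $\Psi_f(x,y)$ the number of positive integers $n\le x$ for which $f(n)$ is $y$-smooth. Bober, Fretwell, Martin and Wooley \cite[Theorem 1.1]{BFMW} showed that a quadratic $f$ has substitutions $g\in\Z[t]$, of large degree $k$, for which all irreducible factors of $f(g(t))$ have degree $O(k/\sqrt{\log\log k})$. They deduced that $f(n)$ is $n^\eps$-smooth infinitely often, for each $\eps>0$. Such a substitution takes only $O(x^{1/k})$ values up to $x$, and in their construction $k$ is doubly exponential in $1/\eps$. On the other hand, Martin \cite{Mar} predicts that $\Psi_f(x,x^{1/u})\sim\rho(2u)x$ for irreducible quadratic $f$ and fixed $u$, where $\rho$ is Dickman's function.

\begin{question*} Let $f\in\Z[t]$ be quadratic. How many of its values are $n^\eps$-smooth, and how quickly may $\eps$ tend to $0$?\end{question*}

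Our main result addresses both parts of this question.

\begin{theorem}\label{main} Let $f\in\Z[t]$ be quadratic. There is a number $C=C(f)$ such that, whenever $x$ is large in terms of $f$ and $1\le u\le(\log x)^{1/30}$, one has
$$\Psi_f(x,x^{1/u})\ge\frac{x}{(\log x)^C}\exp\left(-Cu(\log 2u)^2\right).$$
\end{theorem}

Discarding the integers $n\le x^{1/2}$, we obtain two strengthenings of \cite[Corollary 1.2]{BFMW}.

\begin{corollary}\label{cor} Let $f\in\Z[t]$ be quadratic.
\begin{enumerate}
\item[(i)] For each $\eps>0$, the number of $n\le x$ for which $f(n)$ is $n^\eps$-smooth is $\gg_{f,\eps}x(\log x)^{-C}$, where $C$ is independent of $\eps$.
\item[(ii)] There are $x^{1-o(1)}$ integers $n\le x$ for which $f(n)$ is $\exp(2(\log n)^{29/30})$-smooth.
\end{enumerate}
\end{corollary}

For irreducible quadratics, the earlier lower bounds of size $x^{1-o(1)}$ known to us all require $u<2$. Dartyge, Martin and Tenenbaum \cite{DMT} proved that $\Psi_f(x,x^{1+\eps})\gg x$. For $f=t^2+1$, Dartyge \cite{Dar} obtained $\Psi_f(x,x^\alpha)\gg x$ when $\alpha>149/179$. Harman \cite{Har1,Har2} lowered this exponent to $4/5$ and then further, though not below $1/2$. More is known for $t(t+1)$. Here Hildebrand \cite{Hil} obtained positive lower density for every fixed $u$, and the preprint \cite{OA2} gives the expected asymptotic formula. Tao and Ter\"av\"ainen \cite{TT} obtain that formula at almost all scales for $u\le c\log\log x/\log\log\log x$. Thus for $t(t+1)$ it is only the longer range of $u$ in Theorem \ref{main} that appears to be new.

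We do not obtain the conjectured positive proportion. Every $n$ that we count has a divisor of $f(n)$ comparable with $n$, and for irreducible $f$ one expects such $n$ to have density zero. Nor do we obtain $n^\eps$-smooth values in higher degree. For general cubics the best exponent known to us is $3/4+\eps$, due to Nguyen Cung and Duong Hong \cite{ND}, who improved on Schinzel \cite{Sch}. We can, however, extend the factorisation theorem of \cite{BFMW} to cubics if Laurent polynomials are allowed.

\begin{theorem}\label{cubic} Let $f\in\Z[t]$ be an irreducible cubic. For arbitrarily large $k$ there is a non-constant $g(t)=At^k+Bt^{-k}+C$, with $A,B,C\in\Q$, such that all irreducible factors of $t^{3k}f(g(t))$ in $\Q[t]$ have degree $O(k/\sqrt{\log\log k})$.\end{theorem}

This result, proved in \S8, yields smooth values only at rational arguments.

The proof of Theorem \ref{main} uses no polynomial substitution. If $v,v'$ is a basis of an ideal of norm $m$ in a quadratic ring attached to $f$, then $N(v)N(v')/m^2$ is essentially a value of $f$. We count bases for which both norms are smooth. After the preparations of \S\S2 and 3, we show in \S4 that this count is close to a linear combination of counts in which the determinant $m$ is replaced by $mt$, with $t$ varying. These are treated in \S\S5 and 6, and the argument is concluded in \S7.

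Several of the ideas come from work on correlations of multiplicative functions. Dilation by small primes is central to the work of Tao \cite{Tao}. High traces were introduced in this setting by Helfgott and Radziwi\l\l\ \cite{HR}, and developed for products of primes by Pilatte \cite{Pil}. The idea of letting adjacent vertices share many primes, and of comparing with a model in which those primes are independent, belongs to \cite{OA1}; see also Walsh \cite{Wal}. We need a version for planar lattices with a much larger saving, and we prove it from first principles. The division of frequencies in \S5 follows Matom\"aki and Radziwi\l\l\ \cite{MR}, and the handling of determinants in \S6 is in the spirit of Friedlander and Iwaniec \cite{FI}.

Implicit constants, and positive constants $c_1,c_2,\dots$, may depend on $f$. We write $e(\alpha)=e^{2\pi i\alpha}$, and $x$ is always sufficiently large.

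\section{A lattice construction} We may suppose that $f(t)=at^2+bt+c$ has $a>0$, $c\ne0$ and $\Delta=b^2-4ac\ne0$. Indeed, a multiple of $(a't+b')^2$ may be replaced by $(a't+b')(a't+b'+1)$, and the other conditions are secured by a change of sign and a translation. Put $\cO=\Z[\theta]=\Z[t]/(t^2-bt+ac)$ and $\bar\theta=b-\theta$, and identify $v=v_1+v_2\theta$ with $(v_1,v_2)$. Writing $N(v)=v\bar v$ and $[v,v']=v_1v_2'-v_2v_1'$, we have
\begin{equation}\label{ring}
\bar vv'=(v_1v_1'+bv_2v_1'+acv_2v_2')+[v,v']\theta,\qquad N(an+\theta)=af(n).
\end{equation}
Let $\sigma_1,\sigma_2$ be the two homomorphisms of $\R$-algebras $\cO\otimes\R\to\mathbb C$, with $\sigma_1\theta-\sigma_2\theta=\sqrt\Delta$. Write $\cC(\eta)$ for the cone $v_1>0$, $|v_2|\le\eta v_1$, and fix $\eta>0$ small in terms of $f$. On $\cC(10\eta)$ one has $N(v)\asymp v_1^2$, and the {\it angle}
$$\vartheta(v)=\Delta^{-1/2}\log(\sigma_1v/\sigma_2v)$$
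is a smooth real function of $v_2/v_1$ with derivative $\asymp1$. Angles add under multiplication, and
\begin{equation}\label{sinh}
[v,v']=2\Delta^{-1/2}\sqrt{N(v)N(v')}\,\sinh\bigl(\tfrac12\sqrt\Delta\,(\vartheta(v')-\vartheta(v))\bigr).
\end{equation}

We often use two elementary facts about an ideal $\Lambda=\varpi\cO$ with $N(\varpi)>0$.
\begin{enumerate}
\item[(A)] If $v$ is $l$ times a primitive vector of $\Lambda$, and $v_1>0$, then there are $O(l)$ vectors $v'\in\Lambda$ with $v_1'\ll v_1$ and $[v,v']$ prescribed.
\item[(B)] There are $O(R^2/N(\varpi))$ points of $\Lambda\cap\cC(10\eta)$ with $v_1\le R$.
\end{enumerate}
In (A), the solutions differ by multiples of $v/l$. In (B), there are no points unless $R^2\gg N(\varpi)$, and the slopes of distinct primitive points differ by at least $N(\varpi)/R^2$. One then sums over multiples.

There is a set of primes $p\equiv1\pmod{3a}$, not dividing $c\Delta$, which are norms $p=N(\pi_p)$ from $\cO$, and whose counting function is $c_1\,\mathrm{li}(y)+O(y\exp(-c_2\sqrt{\log y}))$. We call them {\it admissible}. When $\Delta$ is not a square, take the primes splitting completely both in the narrow ring class field of $\cO$ and in the $3a$-th cyclotomic field, and multiply by units to ensure that $|\sigma_j\pi_p|\asymp\sqrt p$. When $\Delta$ is a square, take $p\equiv1\pmod{3a\Delta}$, with $\sigma_1\pi_p=p$ and $\sigma_2\pi_p=1$. Extend $\pi_m$ completely multiplicatively to products $m$ of admissible primes. Since $p\nmid\Delta$, the vector $\pi_m$ is primitive. Since $\theta\notin\pi_p\cO$, for squarefree $m$ the ideal $\pi_m\cO$ is defined by a congruence $v_2\equiv\varrho v_1\pmod m$.

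Let $C_0$ be a large constant, to be chosen in \S7, and put
\begin{gather*}
h=\lceil C_0u\log2u\rceil,\quad r=16h,\quad w=r\lceil\log\log x\rceil^2,\quad z=\exp(w^4),\\
J=w^8,\quad H=z^{2J},\quad k=w^{12},\quad D=w^{25},\quad X^2=x/(20z^r).
\end{gather*}
We take $x$ large in terms of $C_0$, and implicit constants are independent of $C_0$ until it is chosen. Since $u\le(\log x)^{1/30}$, we have $w^{29}=o(\log x)$. Thus
\begin{equation}\label{sizes}
H^{1/k}=e^2,\qquad H^k=e^{o(D)},\qquad z^D=x^{o(1)}.
\end{equation}
By the pigeonhole principle, a positive proportion of the admissible primes in $[z,z(1+1/r)]$ form a set $\cP$ such that $\pi_p/\pi_{p_0}\in\cC(\eta)$ for all $p\in\cP$, where $p_0\in\cP$ is fixed. Then
$$L=\sum_{p\in\cP}\frac1{p+1}\asymp\frac1{rw^4},\qquad w^{-5}\le L\le w^{-1},\qquad|\cP|\ge zL.$$

A {\it frame} of a lattice $\Lambda$ of index $m$ in $\Z^2$ is a basis $(v,v^*)$ with $[v,v^*]=m$. Frames fall into $|\mathrm{SL}_2(\Z/n\Z)|$ classes modulo $n\Lambda$. The following estimate is of a standard kind.

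\begin{lemma}\label{frames} Let $m,n,E$ be positive integers of size $x^{o(1)}$, and let $\Lambda$ be the lattice $v_2\equiv\varrho v_1\pmod m$. Let $\cK\subseteq[-Ex^{1/2},Ex^{1/2}]^3$ be a convex set on which $y_1\ge x^{1/2}/E$. Then the number of frames of $\Lambda$ in a given class modulo $n\Lambda$, with $(v_1,v_2,v_1^*)\in\cK$, is
$$\frac1{\zeta(2)\,m\,|\mathrm{SL}_2(\Z/n\Z)|}\int_\cK\frac{d\mathbf y}{y_1}+O(x^{49/50}).$$
\end{lemma}

\begin{proof} Using coordinates in the basis $(1,\varrho),(0,m)$, we may suppose that $m=1$. We then count solutions of $\alpha\delta-\beta\gamma=1$, with $(\alpha,\gamma,\beta)\in\cK$, congruent to a given solution $(\alpha_0,\beta_0,\gamma_0,\delta_0)$ modulo $n$. Put $R=x^{1/2}$, and first let $\cK$ be a cube of side $M=R^{9/10}$. Fix $\alpha\equiv\alpha_0\pmod n$, and write $\alpha=\alpha_1\alpha_2$ with $\alpha_1\mid n^\infty$ and $(\alpha_2,n)=1$. We require
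$$\beta\equiv\beta_0,\ \gamma\equiv\gamma_0\pmod n,\qquad\beta\gamma\equiv\alpha\delta_0-1\pmod{\alpha n}.$$
There are exactly $\alpha_1$ solutions modulo $\alpha_1n$, because $(\beta_0,\alpha_1)=1$. Modulo $\alpha_2$ the condition is $\beta\gamma\equiv-1$. By completion of sums and Weil's bound for Kloosterman sums, the number of pairs $\beta,\gamma$ is
$$\frac{M^2\phi(\alpha_2)}{n^2\alpha\alpha_2}+O(\alpha_1R^{1/2+o(1)}).$$
The case $n=1$ shows that this number is always $O(M^2/\alpha)$. If $\alpha_1>R^{1/10}$, then $\alpha$ has a divisor $d\mid n^\infty$ in $(R^{1/10},nR^{1/10}]$. The number of such $\alpha$ is $\ll MR^{-1/20}\sum_{d\mid n^\infty}d^{-1/2}=MR^{-1/20+o(1)}$. Also, the sum of $\phi(\alpha_2)/\alpha_2$ over our range of $\alpha$ is $Mn^{-1}\prod_{p\nmid n}(1-p^{-2})+O(\log x)$. Since $|\mathrm{SL}_2(\Z/n\Z)|=n^3\prod_{p\mid n}(1-p^{-2})$, the formula holds for a cube with error $M^3R^{-21/20+o(1)}$. In general we cover $\cK$ by cubes, of which $O((ER/M)^2)$ meet its boundary.
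\end{proof}

\section{A random model} Our next aim is to show that the ideals $\pi_p\cO$, viewed from a typical frame, behave like independent random lattices. A {\it configuration} $\omega$ assigns to each $p\in\cP$ a line $\omega_p$ through the origin of $\mathbb F_p^2$. We write $v\in\omega_p$ if $v$ reduces into this line. The symbol $\E$ denotes the uniform average over all configurations, and $\omega^0$ is the configuration defined by the ideals $\pi_p\cO$.

An {\it atom} is a pair $(p,\ell)$, with $p\in\cP$ and $\ell$ such a line. It has {\it weight} $1/(p+1)$, and is {\it active} when $\omega_p=\ell$. A function of $\omega$ with values in $[-1,1]$ is {\it simple} if it is determined by which atoms are active in some family of total weight at most $10k$. A function is {\it tractable} if it is a linear combination of simple functions whose coefficients have absolute sum at most $H^{O(k)}$.

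\begin{lemma}\label{poly} If $\Phi$ is simple, there are polynomials $\Phi_0,\Phi_1$ of degree at most $D$ in the indicators of atoms, with coefficients of absolute sum $x^{o(1)}$, such that $|\Phi-\Phi_0|\le\Phi_1$ and $\E\Phi_1^2\le e^{-4D}$.\end{lemma}

\begin{proof} Let $A$ be the set of active atoms in the family. M\"obius inversion gives $\Phi=\sum_{B\subseteq A}c_B$, with $|c_B|\le2^{|B|}$. Let $\Phi_0$ be the part with $|B|<D$, and put $\Phi_1=3^D\binom{|A|}D$. When $|A|<D$ we have $\Phi=\Phi_0$. Otherwise $\binom{|A|}j\le\binom{|A|}D\binom Dj$ for $j\le D$, and so $|\Phi-\Phi_0|\le\Phi_1$. By independence,
$$\E\Phi_1^2\le9^D\,\E\Bigl(\binom{|A|}D2^{|A|}\Bigr)\le18^De^{10k}\frac{(10k)^D}{D!}\le e^{-4D}.$$
There are $O(z^2)$ atoms, so the bound on the coefficients follows from (\ref{sizes}).
\end{proof}

Put $\cR=\{v\in\cC(\eta):1\le v_1\le2\}$. A {\it state} is a pair $\xi=(v,P)$, where $P$ is a product of $J$ distinct primes of $\cP$, and $v$ is a primitive vector of $\Z^2$ lying in $X\sqrt P\,\cR$. It is {\it active} if $v\in\omega_p$ for all $p\mid P$. Note that $P\le H$ and $X\le v_1\le HX$.

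For primitive $v\in\cC(\eta)$ with $X\le v_1\le HX$, let $\gamma_v=(v,v^*)\in\mathrm{SL}_2(\Z)$ be the frame with $0\le v_1^*<v_1$. There are $H^{O(1)}$ states $(v',P')$ with $|[v,v']|\le H^4$. We call the set of corresponding pairs $(\gamma_v^{-1}v',P')$ the {\it type} of $v$. A {\it local sum} is a sum $\sum_v\Phi_v(\gamma_v^{-1}\omega)$ over these $v$, in which $\Phi_v$ is tractable and depends only on the type of $v$.

\begin{lemma}\label{transfer} Every local sum $S$ satisfies $S(\omega^0)=\E S+O(X^2e^{-D/2})$.\end{lemma}

\begin{proof} The $O(HX)$ vectors $v$ whose slope lies within $H^4/X^2$ of $\pm\eta$ contribute negligibly. For the others, the type is determined by which of the inequalities
$$X\sqrt{P'}\le jv_1+j'v_1^*\le2X\sqrt{P'}\qquad(|j|,|j'|\le H^{O(1)})$$
hold. We may therefore divide the range of $(v_1,v_2,v_1^*)$ into $H^{O(1)}$ convex sets, on each of which a single function $\Phi$ occurs.

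Consider a monomial involving at most $D$ primes, with product $n$. The group $\mathrm{SL}_2(\Z/n\Z)$ is transitive on the choices of lines at these primes. By Lemma \ref{frames}, replacing the monomial by its mean alters its sum over one convex set by $O(n^3x^{49/50})$. Applying this to $\Phi_0$ and $\Phi_1$, we see that replacing a simple function by its mean costs at most $xH^{O(1)}e^{-2D}+x^{49/50+o(1)}$. The lemma now follows from (\ref{sizes}).
\end{proof}

\section{An alternating sum of correlations} In this section we relate a correlation with fixed determinant to correlations in which the determinant varies. A {\it random prime} takes the value $p\in\cP$ with probability $1/(L(p+1))$. Let $0\le i\le h$ and $s=r+i$, and consider tuples
$$\bfm\in\cP^{J-s},\qquad\bfq,\bfq'\in\cP^s,\qquad\bft\in\cP^i,$$
with respective products $m,q,q',t$. An {\it edge} of level $i$ consists of such tuples, with $mqq'$ squarefree, and of states
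$$\xi=(v,mq),\quad\xi'=(v',mq')\quad\text{satisfying}\quad|[v,v']|=mt.$$
Its {\it mass} is the probability that independent random primes form these four tuples. We write $\int_i$ for summation over edges of level $i$, weighted by mass. Similarly, a state $(v,P)$ has mass $J!L^{-J}\prod_{p\mid P}(p+1)^{-1}$, and $\int$ denotes the weighted sum over states. Their total mass is $O(\cN)$, where
$$\cN=X^2(|\cP|/L)^J.$$
On an edge we have $1/6\le v_1'/v_1\le6$. By (A), the tuples and one of $v,v'$ therefore determine the other in $O(1)$ ways.

The vectors $v,v'$ span the same line modulo each prime dividing $m$. Hence $\xi$ and $\xi'$ are both active with probability $\prod_{p\mid mqq'}(p+1)^{-1}$. For real functions $\psi,\psi'$ on states, define the symmetric form
$$B_i^\omega(\psi,\psi')=\int_i\psi(\xi)\psi'(\xi')\,\mathbf1_{\xi,\xi'\text{ active}}\prod_{p\mid mqq'}(p+1),$$
and put $B_i=B_i^{\omega^0}$. In this sum each choice of $\bfm,\bfq,\bfq'$ carries the same weight $L^{-J-s}$.

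\begin{proposition}\label{alt} For all functions $\psi,\psi'$ on states with values in $[-1,1]$, one has
$$\sum_{i=0}^h(-1)^i\binom hiB_i(\psi,\psi')\ll2^{-h}\cN.$$
\end{proposition}

We first treat the analogue in which states need not be active.

\begin{lemma}\label{free} For all real functions $\psi,\psi'$ on states, one has
$$\sum_{i=0}^h(-1)^i\binom hi\int_i\psi(\xi)\psi'(\xi')\ll2^{-h}\Bigl(\int\psi^2\Bigr)^{1/2}\Bigl(\int\psi'^2\Bigr)^{1/2}.$$
\end{lemma}

\begin{proof} Suppose that $\int\psi^2=\int\psi'^2=1$. Given one of $\bfq,\bfq'$, the other meets it with probability at most $s^2/(zL)$. By Cauchy's inequality we may thus drop the condition $(q,q')=1$, with a negligible error.

Regard $\psi$ and $\psi'$ as functions of a primitive vector $v$ with $v_1>0$ and of random primes $p_1,\dots,p_J$, vanishing unless $(v,p_1\cdots p_J)$ is a state. They are symmetric in the primes. Let $\mathcal T$ be the operator which keeps the primes fixed and sums over those $v'$ with $|[v,v']|=p_{r+1}\cdots p_J$ and $1/6\le v_1'/v_1\le6$. By (A), it has norm $O(1)$. Let $E_j$ average over $p_j$, and put $E_S=\prod_{j\in S}E_j$. Write $S_0=\{1,\dots,r\}$ and $S_1=\{r+1,\dots,r+h\}$. Our sum is then
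$$\sum_{I\subseteq S_1}(-1)^{|I|}\langle\mathcal TE_IE_{S_0}\psi,E_IE_{S_0}\psi'\rangle,$$
the primes indexed by $I$ playing the part of $\bft$. Now
\begin{equation}\label{tensor}
\sum_{I\subseteq S_1}(-1)^{|I|}E_I\otimes E_I=\prod_{j\in S_1}\bigl((1-E_j)\otimes1+E_j\otimes(1-E_j)\bigr).
\end{equation}

Let $A\subseteq S_1$. As $A'$ runs over the subsets of $S_0\cup A$ of size $|A|$, the functions $E_{(S_0\cup A)\setminus A'}\prod_{j\in A'}(1-E_j)\psi$ are mutually orthogonal projections of $\psi$. By symmetry they have equal norms. Hence
$$\Bigl\|E_{S_0}\prod_{j\in A}(1-E_j)\psi\Bigr\|^2\le\binom{r+|A|}{|A|}^{-1}\le16^{-|A|},$$
and likewise for $\psi'$. Each of the $2^h$ terms obtained by expanding (\ref{tensor}) therefore contributes $O(4^{-h})$.
\end{proof}

To restore the condition of activity we must exclude some states. Given $\xi=(v,P)$, consider the vectors $v'$ occurring in states $(v',P')$ for which $P$ and $P'$ share at least $J-2r$ primes. On these vectors define the measure
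$$\sigma_\xi(v')=\sum_{i=0}^h\mathrm{Prob}\bigl(mt=|[v,v']|\bigr),$$
where $m$ is a uniformly chosen divisor of $P$ with $J-r-i$ prime factors, and $t$ is a product of $i$ random primes. Its total mass is $O(h)$. Since $t$ and $v'$ determine $m$, each point has mass at most
$$\kappa=(h+1)(r/J)^r\le(h+1)w^{-7r}.$$

Call an atom $(p,\ell)$ with $p\nmid P$ {\it heavy} for $\xi$ if the vectors in $\ell$ have total mass $\sigma_\xi(\ell)>2\kappa$. The pairs of distinct vectors in $\ell$ then have mass at least $2\kappa^2$. Distinct vectors $v',v''$ in the support of $\sigma_\xi$ satisfy $0<|[v',v'']|\le12H$, so they lie on a common line for at most $3J$ primes of $\cP$. The number of heavy atoms is therefore $O(Jh^2/\kappa^2)$, which is less than $e^w$.

We say that $\xi$ is {\it tame} if none of its heavy atoms is active, and $v\in\omega_p$ for at most $r$ primes $p\nmid P$. A function $\psi(\xi,\omega)$ is {\it adapted} if it is independent of the $\omega_p$ with $p\mid P$, and vanishes unless $\xi$ is tame. Let $\mathrm{Var}_p$ denote variance with respect to $\omega_p$ alone, and put
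$$\|\psi\|^2=\int\E\psi^2,\qquad\cI(\psi)=\int\sum_{p\in\cP}\E\,\mathrm{Var}_p\psi,\qquad\|\psi\|_*^2=\|\psi\|^2+\cI(\psi)/D.$$

\begin{lemma}\label{plant} If $\psi$ and $\psi'$ are adapted, and $0\le i\le h$, then
$$\E B_i^\omega(\psi,\psi')=\E\int_i\psi(\xi,\omega)\psi'(\xi',\omega)+O\left(4^{-h}\|\psi\|_*\|\psi'\|_*\right).$$
\end{lemma}

\begin{proof} Fix an edge. Let $\psi_+$ be the value of $\psi(\xi,\cdot)$ after $\omega_p$ has been reset to the line through $v'$ for each $p\mid q'$. Define $\psi_+'$ similarly, using $v$ and $q$. Conditioning on the activity of $\xi$ and $\xi'$ gives $\E B_i^\omega(\psi,\psi')=\E\int_i\psi_+\psi_+'$.

Let $\delta$ equal $\psi_+-\psi$ if $v'\in\omega_p$ for at most $r$ primes $p\nmid mqq'$, and let $\delta=0$ otherwise. In the latter case $\psi'=\psi_+'=0$. Defining $\delta'$ symmetrically, we have
$$\psi_+\psi_+'-\psi\psi'=\delta\psi'+\psi\delta'+\delta\delta'.$$
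By Cauchy's inequality, it suffices to show that $\E\int_i\delta^2\ll16^{-h}\|\psi\|_*^2$.

Fix $\xi$ and $v'$, and reset the lines at $q_1',\dots,q_s'$ one at a time. Write $g_{p,\ell}(\omega)$ for the square of the change in $\psi(\xi,\omega)$ when $\omega_p$ is reset to $\ell$. If $\delta\ne0$, then at every stage at most $3r$ primes $p\nmid P$ have $v'\in\omega_p$. Average over $\omega$ and over the distinct primes $q_1',\dots,q_{j-1}'\nmid P$. The configuration reached after $j-1$ steps has density, relative to the uniform measure, equal to $L^{1-j}$ times the number of such tuples whose lines all contain $v'$. On the configurations that concern us, this is at most $(3r/L)^{j-1}$. We now average over $q_j'$ and sum over $v'$, obtaining
$$\E\int_i\delta^2\le s^2(3r/L)^{s-1}\int\sum_{p\nmid P}\frac1{L(p+1)}\sum_\ell\sigma_\xi(\ell)\,\E g_{p,\ell}.$$

The mean of $\E g_{p,\ell}$ over $\ell$ is $2\E\,\mathrm{Var}_p\psi$. If $(p,\ell)$ is heavy, then resetting makes $\psi$ vanish, so that $g_{p,\ell}=\psi^2$. Since $3r/L\le w^6$ and $s\le17r/16$, it follows that
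$$\E\int_i\delta^2\ll r^2w^{51r/8}\left(\kappa\,\cI(\psi)+he^wz^{-1}\|\psi\|^2\right)\ll r^3w^{25-5r/8}\|\psi\|_*^2.$$
This suffices, because $r$ is large and $w\to\infty$.
\end{proof}

\begin{proof}[The proof of Proposition \ref{alt}] We first remove the states that are not tame. Condition on both ends of an edge being active. A prime $p\mid q'$ then has $v\in\omega_p$ only if $p\mid t$, and there are at most $h$ such primes. Thus more than $r$ primes $p\nmid mq$ have $v\in\omega_p$ with probability at most $L^{r-h}$. A heavy atom of $\xi$ at a prime not dividing $q'$ is active with probability at most $e^w/z$. Finally, given $\xi$, the tuple $\bfq'$ contains the prime of a heavy atom with probability at most $se^w/(zL)$. Hence
$$\E B_i^\omega(\mathbf1_{\text{not tame}},1)\ll4^{-h}\cN.$$
The quantity averaged here is a local sum, so by Lemma \ref{transfer} the same bound holds at $\omega^0$. We may therefore suppose that $\psi$ and $\psi'$ are supported on tame active states.

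Define a symmetric matrix $M=M^\omega$, indexed by the tame active states and extended by zero, by
$$\sum_{i=0}^h(-1)^i\binom hiB_i^\omega(\psi,\psi')=J!L^{-J}\sum_{\xi,\xi'}M(\xi,\xi')\psi(\xi)\psi'(\xi').$$
Its entry at tame active states $(v,P),(v',P')$ depends only on $P,P'$ and $|[v,v']|$, and is at most $H$ in size. Along an edge the slope changes by at most $H/X^2$. Thus all states within $2k+1$ steps of $(v,P)$ are recorded in the type of $v$. The event that every state on a given path of length at most $2k$ is tame and active is determined by the atoms through its vectors and by their heavy atoms. Its indicator is therefore simple. It follows that the entries of $M^j$ are tractable for $j\le2k$, and that $\mathrm{tr}\,M^{2k}$ is a local sum.

Fix a state $\xi_0$. For $0\le j\le k$, let $\psi_j(\xi,\omega)$ be the entry $M^j(\xi,\xi_0)$, evaluated after resetting the lines at the primes of $\xi$ so that $\xi$ is active. This function is adapted, tractable, and supported on $H^{O(1)}$ states. Use the orthogonal decomposition $\Phi=\sum_{S\subseteq\cP}\Phi^S$ of a function of independent variables, in which $\Phi^S$ depends only on the variables in $S$ and has mean zero in each. One has $\sum_p\E\,\mathrm{Var}_p\Phi=\sum_S|S|\,\E(\Phi^S)^2$. Lemma \ref{poly} bounds the part with $|S|>D$, and gives
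$$\cI(\psi_j)\le D\|\psi_j\|^2+e^{-D},\qquad\|\psi_j\|_*\le2\|\psi_j\|+e^{-D/2}.$$
By Lemmata \ref{free} and \ref{plant},
$$\|\psi_{j+1}\|^2=\E\sum_{i=0}^h(-1)^i\binom hiB_i^\omega(\psi_j,\psi_{j+1})\ll2^{-h}\|\psi_j\|_*\|\psi_{j+1}\|_*.$$
Hence $\|\psi_{j+1}\|\le c_32^{-h}\|\psi_j\|+e^{-D/2}$. Since $\|\psi_0\|\le1$, we obtain
$$\E M^{2k}(\xi_0,\xi_0)=\frac{L^J}{J!}\|\psi_k\|^2\ll(c_32^{-h})^{2k}.$$
Summing over $\xi_0$ and applying Lemma \ref{transfer}, we find that at $\omega^0$ one has
$$\mathrm{tr}\,M^{2k}\le X^2H^{O(1)}(c_32^{-h})^{2k}.$$

From now on $\omega=\omega^0$, and we use counting measure on active states. By (B), they number $O(\cN_0)$, where $\cN_0=\cN L^J/J!\ge X^2$. The matrix $M^{2k}$ is positive semi-definite and has $H^{O(1)}$ non-zero entries in each row. As $|\psi|\le1$, it follows that $\langle M^{2k}\psi,\psi\rangle\le H^{O(1)}\mathrm{tr}\,M^{2k}$. The spectral theorem and H\"older's inequality give
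$$\|M\psi\|_2^{2k}\le\|\psi\|_2^{2k-2}\langle M^{2k}\psi,\psi\rangle.$$
Since $H^{1/k}=e^2$, we conclude that $\|M\psi\|_2\ll2^{-h}\cN_0^{1/2}$. The proposition follows by Cauchy's inequality.
\end{proof}

\section{A weight detecting smooth norms} We now construct a weight $F$, supported on elements of smooth norm, such that $F-1$ has small mean in most narrow sectors. Let $u_0$ be the even integer with $4u\le u_0<4u+2$, and put $y=x^{1/u_0}$. The admissible primes in $[y^{1-2/u_0},y^{1-1/u_0}]$ have reciprocal sum $L_0\gg1/u_0$. To each $u_0$-tuple $\mathbf l$ of them associate $\lambda=\pi_{l_1}\bar\pi_{l_2}\pi_{l_3}\cdots\bar\pi_{l_{u_0}}$. Whether or not $\Delta$ is a square, we have
\begin{equation}\label{lam}
x/y^2\le N(\lambda)\le x/y,\qquad|\sigma_j\lambda|\le e^{O(u)}(x/y)^{1/2}.
\end{equation}
Define
$$F(v)=L_0^{-u_0}\,\#\{\mathbf l:v\in\lambda\cO\}.$$
Thus $F$ is a convex combination of the functions $N(\lambda)\mathbf1_{\lambda\cO}$, and $F(\pi_pv)=F(v)$ for $p\in\cP$. When $0<N(v)\le x^{1+o(1)}$, at most $3u_0$ of our primes divide $N(v)$. For such $v$ we therefore have $F(v)\le K$, where $1\le K=\exp(O(u\log2u))$.

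We use the following estimate of Vinogradov (see \cite[Lemmas 6.12 and 6.13]{Tit}). Let $d\ge8$ and $Z\ge2$ be integers, and suppose that $\delta^{-1/3}\le Z\le\delta^{-1}$. If a smooth real function $\varphi$ satisfies $\delta\le|\varphi^{(d)}|/d!\le2\delta$ on $[1,Z]$, then
\begin{equation}\label{vin}
\sum_{j=1}^Ze(\varphi(j))\ll\exp(O(d\log^2d))\,Z^{1-c_4/(d^2\log d)}\log Z,
\end{equation}
with absolute constants.

\begin{lemma}\label{point} Let $\cD\subseteq\cC(5\eta)$ be a convex set on which $x^{1/2}/H\le v_1\le x^{1/2}H$. Suppose that $n\le H$, $|\alpha|\le H$ and $|\beta|\le x^2$. Then, with $v$ restricted to any class modulo $n$, one has
$$\sum_{v\in\cD}(F(v)-1)e(\alpha\log N(v)+\beta\vartheta(v))\ll x\exp\Bigl(-\frac{c_5\log x}{u^3\log2u}\Bigr).$$
\end{lemma}

\begin{proof} Factors $H^{O(1)}$ are negligible in comparison with the asserted saving. Put $M=y^{1/100}$, and divide the plane into squares of side $x^{1/2}M^{-1/8}$. For each $\lambda$, and also for $\lambda=1$, the points of $\lambda\cO$ in our class form a coset of $n\lambda\cO$. By (\ref{lam}), this lattice has a basis of vectors of length at most $x^{1/2}y^{-1/3}$. At a cost of $xH^{O(1)}M^{-1/8}$, we may discard the squares meeting the boundary of $\cD$, and treat $e(\alpha\log N(v))$ as constant on each remaining square. It suffices to show that, on each square, the sum of $N(\lambda)e(\beta\vartheta(v))$ over the coset is independent of $\lambda$ up to an acceptable error.

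If $|\beta|\le M^{20}$, this sum equals $n^{-2}\int e(\beta\vartheta(v))\,dv$, with an error at most $y^{-1/8}$ times the area of the square. Otherwise, choose the integer $d$ with $M^{-2}\le|\beta|M^{-d}<M^{-1}$, so that $20<d\ll u$. Let $v^0$ be the centre of the square, and let $v^1$ be a point of $n\lambda\cO$ nearest to $v^0(1+\eta\theta/d)/M$. Throughout the square,
$$\sigma_j(v^1/v)=M^{-1}(1+\eta\sigma_j\theta/d)(1+O(M^{-1/9})).$$
The $d$-th derivative of $\beta\vartheta$ in the direction $v^1$, divided by $d!$, is
$$\frac{(-1)^{d-1}\beta}{d\sqrt\Delta}\left(\sigma_1(v^1/v)^d-\sigma_2(v^1/v)^d\right)=\frac{(-1)^{d-1}\eta\beta}{dM^d}(1+O(\eta)).$$
Apart from a proportion $O(HM^{-1/8})$, the points of the coset in the square may be partitioned into progressions of difference $v^1$ and length $Z=\lfloor M^{3/4}\rfloor$. The estimate (\ref{vin}) applies to each of them, and shows that in this case the sum is itself acceptably small.
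\end{proof}

For the rest of this section and the next, fix $1\le i\le h$, put $s=r+i$, and fix a tuple $\bfm\in\cP^{J-s}$ of distinct primes. Write
$$\Lambda=\pi_m\cO,\quad T=z^i,\quad Y^2=X^2z^s,\quad R^2=mY^2,\quad U=Y^2/T=x/20,\quad Q=e^w.$$
The notation $A\lessapprox B$ means that $|A|\le e^{o(w)}B$. It absorbs fixed powers of $K$, of $L^{-r}$ and of $(\log x)^r$. In particular, a vector $v\in\cC(10\eta)$ with $v_1\asymp R$ lies in $\pi_q\Lambda$ for only $\lessapprox1$ tuples $\bfq\in\cP^s$.

\begin{lemma}\label{sector} Let $A$ be fixed, and let $n\le Q^A$. Let $\Phi$ be a smooth function of
$$q/z^s,\quad\tilde q/z^s,\quad v/R,\quad\tv/R,\quad[v,\tv]/(mT),$$
whose derivatives of orders $0$ to $7$ are bounded by $Q^A$. Suppose that $\Phi$ vanishes unless $v,\tv\in\cC(\eta)$, $v_1\asymp\tv_1\asymp R$ and $[v,\tv]\ll mT$. Then, with $v$ and $\tv$ restricted to any classes modulo $n$, one has
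$$\sum_{\bfq,\tilde\bfq\in\cP^s}\ \sum_{v\in\pi_q\Lambda}\ \sum_{\tv\in\pi_{\tilde q}\Lambda}(F(v)-1)(F(\tv)-1)\Phi\ll_AY^2TQ^{-A}.$$
\end{lemma}

\begin{proof} Let $\cJ$ be any interval of length $U$, and let $\Lambda'$ be a principal ideal of norm $m'>0$. Consider the points of $\Lambda'\cap\cC(10\eta)$ with $v_1\asymp R$. By (B), at most $O(R^2/(m'l^2))$ of them are $l$ times a primitive vector. By (A) and (\ref{sinh}), each of these has angle within $1/U$ of $O(R^2/(m'U)+l)$ others. Fej\'er's kernel therefore gives, for coefficients $b_v\lessapprox1$ on these points,
\begin{equation}\label{mvt}
\int_\cJ\Bigl|\sum_vb_ve(\beta\vartheta(v))\Bigr|^2d\beta\lessapprox\frac{UR^2}{m'}\Bigl(\frac{R^2}{m'U}+1\Bigr).
\end{equation}

For $v\in\pi_q\Lambda$, put $v^\flat=v\pi_{p_0}/\pi_{q_1}$. On the support of $\Phi$, this lies in a fixed region $\cD=\{v\in\cC(3\eta):R/c_6\le v_1\le c_6R\}$. Define
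$$S(\beta)=\sum_{\bfq\in\cP^s}\ \sum_{v\in\pi_q\Lambda,\ v^\flat\in\cD}(F(v)-1)e(\alpha'\log q+\alpha\log N(v)+\beta\vartheta(v)),$$
with $v$ in the given class. By (\ref{mvt}), we always have $\int_\cJ|S|^2\lessapprox Y^4$. We claim that, for each fixed $B$,
\begin{equation}\label{claim}
\int_\cJ|S|^2\ll_BY^4Q^{-B}\qquad\text{when }|\alpha|\le z\text{ and }\cJ\subseteq[-x^2,x^2].
\end{equation}

To prove this, fix the class of $\pi_{q_1}$ modulo $n$. Since $n<z$, this fixes the class of $v^\flat$. Also $F(v)=F(v^\flat)$. Hence $S$ is a sum of at most $n^2$ products $S_1S_2$, where
$$S_1(\beta)=\sum_{p\in\cP}b_pe(\beta\vartheta(\pi_p/\pi_{p_0})),\qquad|b_p|\le1,$$
and $S_2$ is the sum over $q_2,\dots,q_s$ and $v^\flat\in\pi_{p_0}\Lambda$. As $T\ge z$, the bound (\ref{mvt}) gives $\int_\cJ|S_2|^2\lessapprox Y^4/z^2$. Thus the set on which $|S_1|\le zQ^{-B'}$ contributes acceptably, when $B'$ is large in terms of $A$ and $B$.

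To bound the measure of the remaining set, put $d=\lceil\log U/\log z\rceil$. Distinct products of $d$ elements $\pi_p$ are primitive and have distinct norms, so no two are proportional. By the identity (\ref{sinh}), the corresponding frequencies of $S_1^d$ are $\gg(2z)^{-d}$ apart. Hence $\int_\cJ|S_1|^{2d}\ll(2z)^dd!z^d$, and the remaining set has measure
$$\ll(2dQ^{2B'})^d=\exp(O(w^{-3}\log x)).$$
On this set we apply Lemma \ref{point} to $S_2$, after fixing $q_2,\dots,q_s$ and the class of $v^\flat$ modulo $nmp_0q_2\cdots q_s$. There are $H^{O(1)}$ choices for these. Since $u^3\log2u=o(w^3)$, the claim (\ref{claim}) follows.

Finally, by (\ref{sinh}) we may regard $\Phi$ as a smooth function of the six variables
$$\log\frac q{z^s},\quad\log\frac{\tilde q}{z^s},\quad\log\frac{N(v)}{R^2},\quad\log\frac{N(\tv)}{R^2},\quad\vartheta(v),\quad U(\vartheta(\tv)-\vartheta(v)).$$
After harmless cut-offs in the first two, it has bounded support. Its Fourier transform is thus $\ll Q^{O(1)}(1+|\boldsymbol\alpha|)^{-7}$. Fourier inversion expresses our sum as the integral of this transform, multiplied by a phase, against $S(\alpha_5-U\alpha_6)\tilde S(U\alpha_6)$, where $\tilde S$ has the same shape as $S$. Apply Cauchy's inequality on each unit interval of $\alpha_6$. The range $|\boldsymbol\alpha|\le z$ contributes at most $Q^{O(1)-B}Y^4/U$, and the rest at most $Q^{O(1)}z^{-1}Y^4/U$. Since $Y^4/U=Y^2T$, the lemma follows.
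\end{proof}

\section{The determinant equation on average} Here we show that $F-1$ contributes negligibly to $B_i$ when $i\ge1$. Fix a smooth function $\Upsilon:\R^2\to[0,1]$, supported in $\cR$ and equal to $1$ near $(3/2,0)$. For $\upsilon\in\{1,\theta\}$, put
$$\psi_\upsilon(v,P)=\Upsilon\bigl(v/(X\sqrt P)\bigr)\,\mathbf1_{v\equiv\upsilon\ (\mathrm{mod}\ 3a)}.$$

\begin{proposition}\label{avg} If $1\le i\le h$ and $|\psi'|\le K$, then $B_i((F-1)\psi_\upsilon,\psi')\ll\cN Q^{-1/3}$.\end{proposition}

\begin{proof} Let $\nu(t)/T$ be the probability that $i$ random primes have product $|t|$. Then $\nu(t)\lessapprox1$, and $\nu$ is supported on $T\le|t|\le3T$. Write $\langle v,v'\rangle=[v,v']/m$, and let $\cV$ be the set of $v\in\Lambda\cap\cC(\eta)$ with $R\le v_1\le6R$. By (B), we have $|\cV|\ll Y^2$. Put
$$G(v)=(F(v)-1)\,\mathbf1_{v\equiv\upsilon\ (\mathrm{mod}\ 3a)}\sum_{\bfq\in\cP^s,\ v\in\pi_q\Lambda}\Upsilon\bigl(v/(X\sqrt{mq})\bigr).$$
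Let $G'(v')$ be the sum of $\psi'(v',mq')$ over those $\bfq'$ for which $(v',mq')$ is an active state. Both functions are supported on $\cV$, and are $\lessapprox1$. A dagger will restrict $v$ and $\tv$ to primitive vectors of $\Lambda$.

The contribution of $\bfm$ to $B_i$ is $L^{-J-s}T^{-1}\Sigma$, where $\Sigma$ differs by $\lessapprox Y^2T/z$ from
$$\sideset{}{^\dagger}\sum_v\sum_{v'}\nu(\langle v,v'\rangle)G(v)G'(v').$$
Indeed, the summands agree unless $v$ lies in $p\cO$ or $\pi_p^2\cO$ for some $p\in\cP$, or $\langle v,v'\rangle$ shares a prime with $N(v)$. By (B), the first case concerns $\lessapprox Y^2/z$ vectors $v$. In the second, each $v$ allows $\lessapprox T/z$ determinants. Since $|\cP|\ge zL$, it suffices to prove that $\Sigma\lessapprox Y^2TQ^{-1/2}$.

Fix a smooth function $W\ge\mathbf1_{[1,6]}$ supported in $[1/2,7]$. By Cauchy's inequality in $v'$, we need only show that
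\begin{equation}\label{goal}
\sideset{}{^\dagger}\sum_{v,\tv}G(v)G(\tv)\sum_{v'\in\Lambda}\nu(t)\nu(\ttil)W(v_1'/R)\lessapprox Y^2T^2/Q,
\end{equation}
where $t=\langle v,v'\rangle$ and $\ttil=\langle\tv,v'\rangle$. Put $g=\langle v,\tv\rangle$. Then $gv'=t\tv-\ttil v$, and so $g\ll T$. By (A), the values of $v,g,t$ determine $\tv$ and $v'$ in $O(1)$ ways. The terms with $|g|\le2T/Q$, and those with $(t,g)>1$, therefore contribute acceptably. We discard the latter terms, and insert a factor $W_1(gQ/T)$, where $W_1$ is smooth, vanishes on $[-1,1]$ and equals $1$ outside $[-2,2]$.

Write $\tv=\varrho v+gv^*$, where $(v,v^*)$ is a frame of $\Lambda$ and $0\le\varrho<|g|$. Then $(\varrho,g)=1$, and the vector $(t\tv-\ttil v)/g$ lies in $\Lambda$ precisely when $\ttil\equiv\varrho t\pmod g$. The inner sum in (\ref{goal}) thus becomes
\begin{equation}\label{chars}
\frac1{\phi(|g|)}\sum_{\chi\bmod|g|}\chi(\varrho)\sum_{t,\ttil}\nu(t)\chi(t)\nu(\ttil)\bar\chi(\ttil)\,W\Bigl(\frac{t\tv_1-\ttil v_1}{gR}\Bigr).
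\end{equation}

Consider first the characters of conductor exceeding $Q^6$. Since $|g|\ge T/Q$, partial summation removes $W$ at the cost of a factor $O(Q^2)$. The inner sum is then $S(\chi)\overline{S'(\chi)}$, where $S$ and $S'$ are sums of $\nu(t)\chi(t)$ over intervals independent of $v$ and $\tv$. By Lemma \ref{frames}, each pair $(g,\varrho)$ arises from $O(Y^2/|g|)$ pairs $v,\tv\in\cV$. Cauchy's inequality and orthogonality in $\varrho$ bound the total contribution by
$$\lessapprox Q^2Y^2\Bigl(\sum_{1\le g\ll T}\frac1{\phi(g)}\sum_{\substack{\chi\bmod g\\ \mathrm{cond}\,\chi>Q^6}}|S(\chi)S'(\chi)|^2\Bigr)^{1/2}.$$
Here $SS'$ is a character sum of length $O(T^2)$ with coefficients $\lessapprox1$. Write $g=nl$, where $n$ is the conductor, and absorb coprimality to $l$ into the coefficients. The large sieve \cite[Theorem 7.13]{IK} states that, for $b_j$ supported on $Z$ consecutive integers,
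$$\sum_{n\le N}\frac n{\phi(n)}\sum_{\substack{\chi\bmod n\\ \text{primitive}}}\Bigl|\sum_jb_j\chi(j)\Bigr|^2\le(N^2+Z)\sum_j|b_j|^2.$$
Using this on dyadic ranges of $n$, we find that the sum in parentheses is $\lessapprox(T+T^2Q^{-6})T^2$. These characters therefore contribute $\lessapprox Y^2T^2/Q$, as required.

Each remaining character in (\ref{chars}) is induced by one of at most $Q^{12}$ primitive characters $\chi$, of conductor $n\mid g$. As all prime factors of $t\ttil$ are at least $z$, replacing each by its primitive character costs $\lessapprox Q^{13}Y^2T^2/z$. Fixing $t,\ttil$ and $\chi$, we are left to prove that
\begin{equation}\label{last}
\sideset{}{^\dagger}\sum_{v,\tv}G(v)G(\tv)\frac{|g|}{\phi(|g|)}\mathbf1_{n\mid g}\,\chi(\varrho)\,\Phi_0\lessapprox Y^2TQ^{-13},
\end{equation}
where
$$\Phi_0=\frac T{|g|}W_1\Bigl(\frac{gQ}T\Bigr)W\Bigl(\frac{t\tv_1-\ttil v_1}{gR}\Bigr)\ll Q.$$
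The factor $\mathbf1_{n\mid g}\chi(\varrho)$ depends only on $v$ and $\tv$ modulo $n$, and we extend it by zero to the other classes.

Replace $|g|/\phi(|g|)$ by the sum of $\mu^2(d)/\phi(d)$ over $d\mid g$ with $d\le Q^{30}$. By (A), this costs $\lessapprox Y^2TQ^{-29}$. Next replace the indicator that $v$ is primitive by the sum of $\mu(l)$ over $l\le Q^{30}$ with $v\in l\Lambda$, and do likewise for $\tv$. By (B), the sum over $\cV$ of the square of the difference is
$$\ll Y^2\sum_{l>Q^{30}}\tau(l)^2l^{-2}\lessapprox Y^2Q^{-30}.$$
By (A), each $v\in\cV$, primitive or not, has $O(T)$ partners $\tv\in\cV$ with $0<|g|\ll T$. Cauchy's inequality thus shows that this replacement costs $\lessapprox Y^2TQ^{-14}$.

Finally, fix $d$ and the two values of $l$, and split $v$ and $\tv$ into residue classes. The left hand side of (\ref{last}) becomes a sum of $Q^{O(1)}$ sums of the kind treated in Lemma \ref{sector}, with moduli and derivatives of size $Q^{O(1)}$. Taking $A$ large in that lemma proves (\ref{last}), and with it the proposition.
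\end{proof}

\section{Counting smooth values} It remains to evaluate a main term, and to pass from frames to values of $f$.

\begin{proof}[The proof of Theorem \ref{main}] We first show that $B_0(\psi_1,\psi_\theta)\gg\cN$. Take $i=0$, and fix one of the $\gg|\cP|^{J+r}$ choices of $\bfm,\bfq,\bfq'$. Consider the frames $(v,v')$ of $\Lambda=\pi_m\cO$ satisfying
$$v\equiv1,\ v'\equiv\theta\pmod{3a},\qquad v\in\pi_q\cO,\quad v'\in\pi_{q'}\cO,\qquad v,v'\notin p\cO\quad(p\mid m).$$
The last condition makes $v$ and $v'$ primitive in $\Z^2$, and the first is compatible with $[v,v']=m$ because $m\equiv1\pmod{3a}$. Among the classes of frames modulo $3amqq'\Lambda$, these conditions select a proportion
$$\gg\prod_{p\mid qq'}\frac1{p+1}\prod_{p\mid m}\Bigl(1-\frac2{p+1}\Bigr)\gg z^{-2r}.$$
The slopes of $v$ and $v'$ differ by $o(1)$. Lemma \ref{frames} therefore supplies $\gg X^2z^{-r}$ such frames at which both factors $\Upsilon$ equal $1$. Hence
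$$B_0(\psi_1,\psi_\theta)\gg L^{-J-r}|\cP|^{J+r}X^2z^{-r}\ge\cN.$$

By the symmetry of $B_0$, we have
$$B_0(F\psi_1,F\psi_\theta)=B_0(\psi_1,\psi_\theta)+B_0((F-1)\psi_1,F\psi_\theta)+B_0((F-1)\psi_\theta,\psi_1).$$
Propositions \ref{alt} and \ref{avg} show that the last two terms are $\ll(2^{-h}K^2+2^hQ^{-1/3})\cN$. Since $K=\exp(O(u\log2u))$, we may now fix $C_0$ so large that
\begin{equation}\label{lower}
B_0(F\psi_1,F\psi_\theta)\gg\cN.
\end{equation}

Consider an edge contributing to (\ref{lower}). The congruences modulo $3$ force $[v,v']=m$. The element $\bar vv'/m$ lies in $\cO$ and is congruent to $\theta$ modulo $a$. By (\ref{ring}), it equals $an+\theta$ for an integer $n$ satisfying
$$af(n)=\frac{N(v)}m\cdot\frac{N(v')}m.$$
Since $0<v_1v_1'/m\le4eX^2z^r$, we have $1\le n\le x$. The integer $N(v)/m$ is $O(x)$, and is divisible by some $N(\lambda)$, which is $y$-smooth. By (\ref{lam}), all its prime factors are therefore $O(y^2)$, and so at most $x^{1/u}$. The same holds for $v'$. Thus $n$ belongs to the set $\mathcal S$ counted by $\Psi_f(x,x^{1/u})$.

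Conversely, fix $\bfm$ and $n$. There are at most $\tau(af(n))$ possibilities for $N(v)$, and each determines $v'/v$. Two frames of $\Lambda$ with the same ratio $v'/v$ differ by multiplication by a unit of $\cO$. Our restrictions on $v$ confine this unit to a bounded region, leaving $O(1)$ choices. Also $qq'\mid af(n)$, so there are at most $(2r)!\,\tau(af(n))$ choices for $\bfq$ and $\bfq'$. It follows from (\ref{lower}) that
$$\cN\ll L^{-J-r}|\cP|^{J-r}K^2(2r)!\sum_{n\in\mathcal S}\tau(f(n))^2,$$
whence $\sum_{n\in\mathcal S}\tau(f(n))^2\ge xw^{-O(r)}$. By a theorem of van der Corput \cite{vdC}, applied to the irreducible factors of $f$, the sum of $\tau(f(n))^4$ over $n\le x$ with $f(n)\ne0$ is at most $x(\log x)^{O(1)}$. Cauchy's inequality now gives
$$\Psi_f(x,x^{1/u})\ge x(\log x)^{-O(1)}w^{-O(r)}.$$
Finally, on considering separately the cases $u\le(\log\log x)^{1/2}$ and $u>(\log\log x)^{1/2}$, we see that
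$$r\log w\ll u(\log2u)(\log2u+\log\log\log x)\ll u(\log2u)^2+\log\log x.$$
The theorem follows.
\end{proof}

\section{Laurent substitutions for cubic polynomials} At the end of \cite[\S4]{BFMW} it is observed that, for cubic $f$, a substitution quadratic in $t^k$ can be made to split half of $f(g(t))$ into cyclotomic pieces. We use $t^k$ and $t^{-k}$ instead, so that the two relevant roots have a rational product. Both halves can then be split by the twisting device of Balog and Wooley \cite{BW}.

\begin{proof}[The proof of Theorem \ref{cubic}] Let $k$ be the product of the primes up to a large bound, and assign these primes alternately to two factors $k_1$ and $k_2$. By Mertens' theorem, $\phi(k_j)/k_j\ll(\log\log k)^{-1/2}$. Let $\alpha$ be a root of $f$. For all but finitely many integers $l$, the element $\beta=(\alpha+l)^k$ is irrational. Fix such an $l$. Then $\beta^{-1},1,\beta$ is a basis of $\Q(\alpha)$, and so $\alpha=A_0\beta+B_0\beta^{-1}+C$ with rational coefficients.

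If $A_0B_0\ne0$, choose an integer $j$ with $j\equiv0\pmod{k_1}$ and $j\equiv1\pmod{k_2}$. Put $s=(B_0/A_0)^jt^k$ and $g(t)=A_0s+B_0/s+C$. Then
$$g(t)-\alpha=\frac{B_0}s\Bigl(\frac s\beta-1\Bigr)\Bigl(\frac{A_0s\beta}{B_0}-1\Bigr).$$
In $\Q(\alpha)[t]$, the monomial $s/\beta$ is a $k_1$-th power, and $A_0s\beta/B_0$ is a $k_2$-th power. Cyclotomic factorisation therefore splits $t^k(g(t)-\alpha)$ into factors of degree $O(k/\sqrt{\log\log k})$. If $A_0B_0=0$, the same conclusion holds with $s=t^k$. Taking norms from $\Q(\alpha)$ to $\Q$ completes the proof.
\end{proof}

\end{document}
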